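# Néel order in the spin-1/2 square-lattice Heisenberg antiferromagnet with two kinds of nearest-neighbor bonds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the $S=1/2$ square-lattice Heisenberg antiferromagnet with a staggered pattern of exchange constants $J_1$ and $J_2$. Its Néel phase is known from spin-wave, series and numerical studies, but for $J_2\ne J_1$ the usual proof by reflection positivity does not apply. We prove that the zero-temperature spontaneous on-site magnetization is at least $0.047$ for all $J_2/J_1$ in an open interval around 1. The order-disorder transition therefore lies strictly above $J_2/J_1=1$. The same bound holds for every sufficiently weak periodic, finite-range, unfrustrated change of the uniform couplings. The uniform model, whose order was established recently, supplies finitely many length scales. All larger scales are controlled by a Lee–Yang property of the ground-state wave function and a percolation argument. The width of the interval is not explicit.

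## I. Introduction

Antiferromagnets with modulated exchange are the standard lattice examples of the quantum order-disorder transition in two dimensions [1]. Ivanov, Krüger and Richter [2] studied the model

$$H=\sum_{J_1\text{ bonds}}\mathbf S_u\cdot\mathbf S_v+\alpha\sum_{J_2\text{ bonds}}\mathbf S_u\cdot\mathbf S_v,\qquad \alpha=J_2/J_1,\quad S=\tfrac12. \tag{1}$$

The $J_2$ bonds join $(x,y)$ to $(x+1,y)$ for even $x+y$, and all other nearest-neighbor bonds are $J_1$ bonds. They found a Néel phase lying between a helicoidal phase and a gapped paramagnet. Its boundaries have also been estimated by series [3], coupled-cluster [4] and Monte Carlo [5] methods.

Much less has been proved. The classical proofs of Néel order use reflection positivity [6,7]. The uniform $S=1/2$ square lattice was settled only recently, by Chadha, Wang, Nosov, Scheer and Khalaf [8], who combined reflection positivity with a computer-assisted certificate. For $\alpha\neq1$ this route is closed, since a horizontal mirror between two rows sends $J_2$ bonds to $J_1$ bonds. Continuity of the energy does not help, because it controls only finitely many length scales.

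The closest earlier work is by Mishra and Senthilkumar [9]. They take finitely many scales from a reflection-positive reference system and reach larger scales through bounds on spin currents. They treat nonuniform Heisenberg couplings in dimensions $d\ge3$. Their result for $d=2$ concerns the Hubbard model with uniform hopping. We follow their division into two ranges of scales, but use a different argument for the large ones.

Here we prove order for Eq. (1), as a case of a more general statement. Fix an even integer $p$ and let $(-1)^u$ be the sublattice sign. Call couplings $J_{uv}$ *admissible* if:

- they are invariant under translations by $p\mathbb Z^2$;
- they vanish for $|u-v|_\infty>p$;
- they are unfrustrated, $(-1)^u(-1)^vJ_{uv}\le0$.

Let $J^0$ equal 1 on nearest-neighbor bonds and 0 elsewhere. On a torus $\Lambda$ with $N=L^2$ sites, where $p$ divides $L$, take

$$H=\sum_{\{u,v\}}J_{uv}\,\mathbf S_u\cdot\mathbf S_v-h\sum_u(-1)^uS^x_u,\qquad 0<h\le1. \tag{2}$$

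For $U\subset\Lambda$ put $\mathbf M(U)=|U|^{-1}\sum_{u\in U}(-1)^u\mathbf S_u$. The ground-state on-site magnetization and transverse fluctuation are

$$m=\langle M^x(\Lambda)\rangle,\qquad V(U)=\langle M^y(U)^2\rangle .$$

The spontaneous magnetization is $m_s=\lim_{h\downarrow0}\liminf_{L\to\infty}m$.

We use the following result on the uniform model, which is Corollary 1.3 of Ref. [9] and rests on Ref. [8]. Let $\omega$ be a translation-invariant state on $\mathbb Z^2$ that minimizes the energy density for $J^0$ at $h=0$. Average it over spin rotations, the symmetries of the square and time reversal. Then the structure factor of one spin component has an atom of weight at least $\gamma=0.00076$ at $(\pi,\pi)$. Since $\mathbf M(B)^2$ has the same expectation before and after this averaging,

$$\omega\big(\mathbf M(B)^2\big)\ge3\gamma\quad\text{for every square }B. \tag{3}$$

**Theorem.** *Fix $p$ and $0<m_*<\sqrt{3\gamma}$, for example $m_*=0.047$. There are positive constants $\epsilon,h_0,A,n_0$ with the following property. If $J$ is admissible, $\max|J_{uv}-J^0_{uv}|\le\epsilon$, $0<h\le h_0$ and $L\ge L_0(h)$, then*

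$$m\ge m_*,\qquad V(U)\le(\ln|U|)^{-A}\quad\text{for all }|U|\ge n_0 .$$

*In particular, the model (1) has $m_s\ge0.047$ whenever $|\alpha-1|\le\epsilon$.*

Section II contains the proof, and Sec. III compares the result with the numerical phase diagram. Three auxiliary calculations are placed in the appendices.

## II. Bounds on the spin fluctuations and on-site magnetization

Throughout, $J$ is admissible, $|J_{uv}|\le K$, and the nearest-neighbor couplings are at least $1/K$. Constants $C,c>0$ may depend on $p,K,m_*$, but never on $h$ or $L$.

### A. The method

We rotate one sublattice by $\pi$ about the $z$ axis, so that

$$H=-\tfrac12\sum|J_{uv}|(S^+_uS^-_v+S^-_uS^+_v)+\sum J_{uv}S^z_uS^z_v-h\sum S^x_u .$$

We write $O(U)=|U|^{-1}\sum_{u\in U}O_u$. Then $V(U)=\langle S^y(U)^2\rangle$, and we put $m_U=\langle S^x(U)\rangle$. For a square whose side is a multiple of $p$, and for disjoint unions of such squares, $m_U=m$.

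Label basis states by the set $\sigma$ of up spins. By the Perron–Frobenius theorem, the ground state $\psi$, of energy $E_0$, is unique and positive. It is invariant under the global spin flip $\sigma\mapsto\sigma^c$. Let $\mathbb P$ and $\mathbb E$ refer to the probability $\psi(\sigma)^2$, and put $\|g\|^2=\mathbb Eg^2$. Define

$$\phi_u(\sigma)=\frac{\psi(\sigma+u)}{\psi(\sigma)}\mathbf 1_{u\notin\sigma},\qquad \bar\phi_u(\sigma)=\frac{\psi(\sigma-u)}{\psi(\sigma)}\mathbf 1_{u\in\sigma}.$$

Since $\phi_u\psi=S^-_u\psi$ and $\bar\phi_u\psi=S^+_u\psi$, both functions have norm at most 1.

**Lemma 1** (Appendix A).

*(a) $\psi(\sigma)\psi(\sigma+u+v)\le\psi(\sigma+u)\psi(\sigma+v)$ for distinct $u,v\notin\sigma$. Thus $\bar\phi_u$ is increasing in $\sigma$.*

*(b) $\langle S^x(U)^2\rangle-m_U^2\le V(U)$.*

*(c) $\mathbb P\big(\phi(U)\le m_U/2\big)\le\exp\!\big[-m_U^2/(320\,V(U))\big]$.*

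For a real function $g$ let $\delta_v(\sigma)=g(\sigma+v)-g(\sigma)$, and define

$$I_v(g)=\sum_{\sigma\not\ni v}\psi(\sigma)\psi(\sigma+v)\,\delta_v(\sigma),$$

$$\mathcal E(g)=\langle g\psi|H-E_0|g\psi\rangle=\sum_{\{\sigma,\sigma'\}}|H_{\sigma\sigma'}|\,\psi(\sigma)\psi(\sigma')\,[g(\sigma)-g(\sigma')]^2 .$$

The spin flip gives $\langle S^y_vS^x_u\rangle=0$ for all $u,v$. Hence

$$I_v\big(\bar\phi(U)\big)=\langle(S^-_v-S^+_v)S^+(U)\rangle=2\langle S^y_vS^y(U)\rangle. \tag{4}$$

By Lemma 1(a), all correlations $\langle S^y_uS^y_v\rangle$ are therefore nonnegative. The double commutator is a sum of local terms, so

$$\mathcal E\big(\bar\phi(U)\big)\le\big\langle[S^-(U),[H,S^+(U)]]\big\rangle\le C/|U|. \tag{5}$$

Now average Eq. (4) over $v\in U$, apply the Cauchy–Schwarz inequality, and keep only the field terms of $\mathcal E$. This gives

$$V(U)\le \frac{C}{|U|\sqrt h}. \tag{6}$$

The task is to replace Eq. (6) by a bound uniform in $h$. Put $\nu(n)=(\ln n)^{-A}$ and consider the hypothesis

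$$V(U)\le\nu(|U|)\quad\text{for all }U\text{ with }|U|\ge n_0. \tag{H}$$

We show that (H) implies the same inequality with an extra factor $1/2$. For small sets this follows by comparison with $J^0$. For large sets, Lemma 1(c) shows that regions with small $\phi$ are rare, and an added up spin can be moved around them. Continuity in $J$ then proves (H).

### B. Estimates from the uniform model

A bar over $V$ or over an expectation denotes the average over all translates of the set. Let $B_\ell$ be a square of side $\ell$.

**Lemma 2.** *Let $\max|J_{uv}-J^0_{uv}|\le\epsilon\le1/2$.*

*(a) For $|U|=n$ and $\ell\le L$,*

$$V(U)\le C_1\big[n^{-1/2}+\epsilon\ell^2+\bar V(B_\ell)\big].$$

*For $J=J^0$ one also has $V(U)\le C_1n^{-1/2}+V(\Lambda)$.*

*(b) Fix $\delta>0$ and a multiple $\ell$ of $p$. If $\epsilon$, $h$ and $1/L$ are small enough, then*

$$m^2\ge3\gamma-\delta-3\bar V(B_\ell).$$

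*Proof.* Part (a) is proved in Appendix C. For (b), return to the frame of Eq. (2). As $\epsilon,h,1/L\to0$, every weak limit of the translation-averaged ground states minimizes the energy density for $J^0$. By Eq. (3) and compactness, eventually $\overline{\langle\mathbf M(B_\ell)^2\rangle}\ge3\gamma-\delta$.

Rotation symmetry about the field gives $\langle M^z(B)^2\rangle=V(B)$. With Lemma 1(b), we obtain $\langle\mathbf M(B)^2\rangle\le m^2+3V(B)$ for every translate $B$ of $B_\ell$. ∎

### C. Extension to all scales

This subsection does not assume that $J$ is close to $J^0$.

**Proposition.** *Choose $A>2$ such that $(8/m_*)(1.2)^{-A/2}\le1/4$. For every $n_0$ there is $N_0=N_0(n_0,A,p,K,m_*)$ with the following property. If $L\ge L_0(h)$, $m\ge m_*$ and (H) holds, then*

$$V(U)\le\tfrac12\nu(|U|)\quad\text{for all }|U|\ge N_0 .$$

Write $n=|U|$. For $n\ge L$ the claim follows from Eq. (6) once $L\ge L_0(h)$. We therefore assume $N_0\le n<L$.

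Let $b$ be the largest multiple of $p$ not exceeding $(\ln n)^{1/6}$, and put

$$r=\lceil n^{0.6}\rceil,\qquad D=\lceil n^{0.1}\rceil .$$

We take $N_0$ so large that $b>p$ and $b^2\ge n_0$. Fix a site $v$ and tile its surroundings by $b\times b$ *blocks*. Distances between blocks are measured in the maximum norm, in units of $b$. Let $R$ be a square of $r\times r$ blocks containing $v$. Everything below takes place within $2D+2$ blocks of $R$. For large $N_0$ this region has side less than $L/2$, so it is planar.

**Good blocks.** Let $\sigma_t$ be the Markov process with jump rates $|H_{\sigma\sigma'}|\psi(\sigma')/\psi(\sigma)$. It has stationary law $\mathbb P$ and transition kernel

$$\psi(\sigma)^{-1}\langle\sigma|e^{-t(H-E_0)}|\sigma'\rangle\,\psi(\sigma').$$

For a block $Q$, let $X_Q$ be the $3\times3$ square of blocks centered on it. Put $s=e^{-b}$. We say that $Q$ *fails* on a trajectory if a spin in $X_Q$ changes during $[0,s]$, or if $\phi(Q)(\sigma_s)<m/2$. The block is *good* for $\sigma$ if, starting from $\sigma$, it fails with probability at most $1/2$. Otherwise it is *bad*.

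Let $F_Q(\sigma)$ be the set of configurations that agree with $\sigma$ outside $X_Q$ and have exactly one more up spin.

**Lemma 3.** *If $Q$ is good for $\sigma$, then $Q$ contains a down spin, and*

$$\psi(\sigma')\ge e^{-Cb^5}\psi(\sigma)\quad\text{for all }\sigma'\in F_Q(\sigma).$$

*Proof.* Let $H'$ be the sum of the terms of $H$ that do not touch $X_Q$. The diagonal part of the omitted terms is bounded by $Cb^2$, and $sb^2\le C$. Restricting the kernel to trajectories with no jump in $X_Q$ gives

$$\frac m4\,\psi(\sigma)\le C\langle\sigma|e^{-s(H'-E_0)}S^-(Q)|\psi\rangle .$$

The operator $S^-(Q)$ commutes with $H'$. Hence some $u\in Q\setminus\sigma$ satisfies

$$\langle\sigma+u|e^{-s(H'-E_0)}|\psi\rangle\ge c\,\psi(\sigma).$$

Let $T$ be the nearest-neighbor hopping part of $-H$ inside $X_Q$. It commutes with $H'$, and $e^{-sH}\ge c\,e^{sT}e^{-sH'}$ entry by entry. Therefore

$$\psi(\sigma')=\langle\sigma'|e^{-s(H-E_0)}|\psi\rangle\ge c\,\langle\sigma'|e^{sT}|\sigma+u\rangle\,\psi(\sigma).$$

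Sorting along a path that visits every site of $X_Q$ turns $\sigma+u$ into $\sigma'$ in $d\le81b^4$ exchanges. The last matrix element is thus at least $(s/2K)^d/d!\ge e^{-Cb^5}$. ∎

Let $o_Q(\sigma)$ be the maximum minus the minimum of $g$ on $F_Q(\sigma)$. Any two elements of $F_Q(\sigma)$ are joined within it by at most $81b^4$ nearest-neighbor exchanges. A given exchange $\{\sigma',\sigma''\}$ arises for at most 9 blocks $Q$, and for at most $2^{9b^2}$ configurations $\sigma$ per block. Lemma 3 and the Cauchy–Schwarz inequality now give

$$\mathbb E\sum_{Q\text{ good}}o_Q^2\le e^{Cb^5}\mathcal E(g). \tag{7}$$

**Connectivity.** A $*$-path of blocks may take diagonal as well as nearest-neighbor steps. Let $q(t)$ be the largest probability that a given block starts a $*$-path of bad blocks reaching distance $t$.

**Lemma 4** (Appendix B). *For large $b$ and $0\le t\le D$,*

$$q(t)\le e^{-(\ln b)^2}(1+t)^{-6}.$$

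Take two blocks of $R$ in one row or column, at positions $0$ and $t_*\le r$. Let $\Gamma$ be the rectangle of blocks within distance $D$ of the segment between them. Suppose that no nearest-neighbor path of good blocks joins them in $\Gamma$.

Then some $*$-connected bad set meets every nearest-neighbor path between them in $\Gamma$. It is either a bad endpoint or the outer boundary of the good cluster of one endpoint, as seen from the other; such a boundary is $*$-connected [10]. The set meets the segment at some position $t$. It must extend to distance $\min(t,t_*-t,D)$ from there, since otherwise a square detour would avoid it. The probability of disconnection is therefore at most

$$2\sum_{t\le D}q(t)+r\,q(D)\le Ce^{-(\ln b)^2}.$$

For $w\in R$, write $w\sim v$ if the blocks of $v$ and $w$ are joined by a good path of at most $Cn^{0.7}$ blocks. Using one horizontal and one vertical rectangle, each with at most $CrD$ blocks, we find

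$$\mathbb P(w\not\sim v)\le Ce^{-(\ln b)^2}. \tag{8}$$

For adjacent good blocks, $F_Q(\sigma)$ and $F_{Q'}(\sigma)$ intersect: both contain $\sigma+u$ for a down spin $u\in Q$. So if $w\sim v$ and $v,w\notin\sigma$, then

$$|\delta_v-\delta_w|\le\Omega,\qquad \Omega^2=Cn^{0.7}\sum_{Q\text{ good}}o_Q^2 .$$

By Eq. (7) and $b\le(\ln n)^{1/6}$, for large $n$,

$$2\,\mathbb E\,\Omega\le n^{0.4}\mathcal E(g)^{1/2}. \tag{9}$$

Let $G$ be the event $|R|^{-1}\sum_{w\sim v}\phi_w\ge m/4$. If $G$ does not occur, then either $\phi(R)<m/2$ or $|R|^{-1}\sum_{w\not\sim v}\phi_w>m/4$. We bound the first case by Lemma 1(c) and (H). We bound the second by Markov's inequality, $\|\phi_w\|\le1$ and Eq. (8). The result is

$$\mathbb P(G^c)\le e^{-c(\ln n)^A}+Ce^{-(\ln b)^2/2}=o\big(\nu(n)^2\big). \tag{10}$$

The last step uses $\ln b\ge\frac17\ln\ln n$.

**Lemma 5.** *For every increasing function $g$,*

$$I_v(g)\le\frac8{m|R|}\sum_{w\in R}I_w(g)+n^{0.4}\mathcal E(g)^{1/2}+4\,\mathbb P(G^c)^{1/2}\|g\|. \tag{11}$$

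*Proof.* First consider the terms of $I_v$ with $\psi(\sigma+v)\le\psi(\sigma)$.

On $G$, multiply $\delta_v\le\delta_w+\Omega$ by $\phi_w$ and sum over $w\sim v$. Since every $\delta_w$ is nonnegative,

$$\delta_v\le\Omega+\frac4{m|R|}\sum_{w\in R}\phi_w\delta_w .$$

Also $\mathbb E\,\phi_w\delta_w=I_w(g)$. The terms with $\sigma\in G$ therefore contribute at most

$$\mathbb E\,\Omega+\frac4{m|R|}\sum_{w\in R}I_w(g).$$

For $\sigma\notin G$ we use

$$\psi(\sigma)\psi(\sigma+v)\delta_v\le\psi(\sigma)\big[\psi(\sigma+v)|g(\sigma+v)|+\psi(\sigma)|g(\sigma)|\big].$$

By the Cauchy–Schwarz inequality, these terms contribute at most $2\,\mathbb P(G^c)^{1/2}\|g\|$.

The remaining terms have $\psi(\sigma+v)>\psi(\sigma)$. The spin flip maps them to terms of the first kind for $\tilde g(\sigma)=-g(\sigma^c)$. This function is increasing and has the same $I_w$, $\mathcal E$ and norm as $g$. Adding the two bounds and using Eq. (9) proves the lemma. ∎

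*Proof of the Proposition.* Take $g=\bar\phi(U)$, which is increasing and has $\|g\|\le1$. Equations (4), (5), (10) and (11) give

$$\langle S^y_vS^y(U)\rangle\le\frac8{m_*}\langle S^y(R)S^y(U)\rangle+o(\nu(n)).$$

The error is uniform in $v$, $U$, $h$ and $L$. Since $|R|\ge n^{1.2}$, hypothesis (H) yields

$$\langle S^y(R)S^y(U)\rangle\le\sqrt{V(R)V(U)}\le(1.2)^{-A/2}\nu(n).$$

Averaging over $v\in U$, we obtain $V(U)\le\nu(n)/4+o(\nu(n))$. This is at most $\nu(n)/2$ when $N_0$ is large. ∎

### D. Proof of the theorem

Put $K=2$ and $\delta=(3\gamma-m_*^2)/2$. We choose the constants in the following order.

1. Take $A$ as in the Proposition.
2. Take $n_0\ge3$ such that $C_1n^{-1/2}\le\nu(n)/4$ for $n\ge n_0$.
3. Take $N_0\ge n_0$ from the Proposition.
4. Take a multiple $\ell$ of $p$ with $\ell^2\ge n_0$, $C_1\nu(\ell^2)\le\nu(N_0)/8$ and $3\nu(\ell^2)\le\delta$.
5. Take $\epsilon\le1/2$ and $h_0\le1$ so small that $C_1\epsilon\ell^2\le\nu(N_0)/8$ and Lemma 2(b) applies for large $L$.

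Fix $h\le h_0$ and $L\ge L_0(h)$. The couplings $J^t=J^0+t(J-J^0)$, $0\le t\le1$, are admissible. Their ground state is nondegenerate and hence continuous in $t$.

At $t=0$, Lemma 2(a) and Eq. (6) give

$$V(U)\le\tfrac14\nu(|U|)+\frac C{N\sqrt h}\qquad(|U|\ge n_0).$$

Thus (H) holds at $t=0$ if $L_0(h)$ is large enough.

Suppose (H) holds at some $t$. Lemma 2(b) gives $m\ge m_*$. Lemma 2(a) gives $V(U)\le\nu(|U|)/2$ for $n_0\le|U|<N_0$, and the Proposition gives the same for $|U|\ge N_0$.

There are only finitely many sets $U$. The set of $t$ for which (H) holds is therefore both open and closed in $[0,1]$. It contains $t=1$, where we conclude that (H) holds and $m\ge m_*$. ∎

## III. Comparison with numerical results and discussion

Let $\alpha_s$ be the right end of the maximal interval containing $\alpha=1$ on which $m_s>0$. For large $\alpha$, Eq. (1) is a weak perturbation of independent singlets. Its infinite-volume ground state is then unique [11], so $m_s=0$. Together with the theorem, this gives

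$$1<\alpha_s<\infty .$$

The model thus has a Néel phase of nonzero width and a transition out of it. In particular, an arbitrarily weak staggered dimerization does not destroy the order.

The estimates of $\alpha_s$ are $5.0$ from second-order spin waves and $2.4$ from exact diagonalization [2], $2.56$ from series [3], and $2.5196(2)$ from Monte Carlo [5]. Our result does not sharpen these numbers. It proves the existence of the ordered phase whose boundary they locate.

The Proposition holds for every $\alpha>0$ and restricts how the order can be lost. As $\alpha$ varies at fixed small $h$ and large $L$, the bound (H) cannot first fail on a large set while $m\ge m_*$. It must fail on a set of fewer than $N_0$ sites, where $N_0$ is independent of $h$ and $L$.

The theorem has several limitations.

- The constant $\epsilon$ is very small, is not explicit, and depends on the period $p$.
- The bound $0.047$ is inherited from Eq. (3). It lies well below the numerical value $m_s\approx0.307$ at $\alpha=1$.
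- Order is proved in the sense of spontaneous magnetization. We do not bound the zero-field structure factor on finite tori.
- The frustrated region $\alpha<0$ is not covered, because the positivity of $\psi$ is lost there.

In conclusion, Néel order of the $S=1/2$ square-lattice antiferromagnet is stable under all weak periodic, finite-range, unfrustrated changes of the exchange. These include the staggered pattern of Ref. [2] and ferromagnetic second-neighbor bonds. Reflection positivity is needed only for the unperturbed model.

## Appendix A: Lee–Yang property of the wave function

The Lee–Yang property of Heisenberg models goes back to Asano and to Suzuki and Fisher [12]. Recent uses appear in Refs. [9,13,14]. The estimate (A1) below is of the Szász type studied by Knese [15], and we give a direct proof.

A polynomial is *stable* if it does not vanish when all its variables lie in the open upper half-plane. We use three standard facts [16].

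- Differentiation, setting a variable to zero, setting variables equal to positive multiples of one variable, and taking limits all preserve stability or give zero.
- So does a linear map $T$ on multi-affine polynomials, provided its symbol $T\prod_u(z_u+w_u)$ is stable in $(z,w)$.
- A quadratic form with nonnegative coefficients is stable if its matrix has exactly one positive eigenvalue.

**Stability of $\psi$.** Let $\Psi(z)=\sum_\sigma\psi(\sigma)\prod_{u\in\sigma}z_u$. The field factor $e^{tS^x_u}$, $t>0$, has symbol

$$(z+w)\cosh(t/2)+(1+zw)\sinh(t/2),$$

which is stable. Each bond factor in the Trotter formula for $e^{-tH}$ has, up to a positive constant, the symbol

$$a_1(z_uz_v+w_uw_v)+a_2(z_uw_u+z_vw_v)+a_3(z_uw_v+z_vw_u).$$

Here $(a_1,a_2,a_3)=(1,a,1+a)$ for antiferromagnetic bonds and $(1+a,a,1)$ for ferromagnetic bonds, with $a\ge0$. In both cases the eigenvalues are proportional to $2+2a,\,0,\,-2,\,-2a$, so the symbol is stable. Applying $e^{-tH}$ to $\prod_u(1+z_u)$, normalizing and letting $t\to\infty$ shows that $\Psi$ is stable.

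**Part (a).** Take $\partial^\sigma\Psi$ and set all variables except $z_u,z_v$ to zero. The result $c_0+c_1z_u+c_2z_v+c_3z_uz_v$ is stable with positive coefficients. Solving for $z_u$ shows that $c_0c_3\le c_1c_2$, which is (a).

**Part (b).** Put $f=\mathbf 1_U/|U|$ and

$$F(x,y)=\langle e^{-yS^+(U)}e^{xS^-(U)}\rangle=\sum_\sigma(\partial^\sigma\Psi)(xf)\,(\partial^\sigma\Psi)(-yf).$$

This is $\prod_u(1-\partial_{z_u}\partial_{w_u})\,\Psi(z)\Psi(-w)$ evaluated at $z=xf$, $w=yf$. The product $\Psi(z)\Psi(-w)$ is stable because $\Psi$ is real. The operator $1-\partial_z\partial_w$ has the stable symbol $(z+z')(w+w')-1$. Hence $F$ is stable, with $F(0,0)=1$.

In particular $F(x,0)$ has only real roots, so $\langle S^-(U)^2\rangle\le m_U^2$. The left side equals $\langle S^x(U)^2\rangle-V(U)$, which proves (b).

**Part (c).** Let $g_1=\partial_x\ln F$ and $g_2=\partial_y\ln F$. By stability, $\operatorname{Im}g_j\le0$ when $\operatorname{Im}x,\operatorname{Im}y>0$. At the origin $g_1=m_U$ and $g_2=-m_U$.

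On the diagonal, $F(\zeta,\zeta)=\prod_i(1+c_i\zeta)$ with real $c_i$. Expanding to second order gives $\sum c_i=0$ and $W:=\sum c_i^2=4V(U)$. Thus, for $\tau>0$,

$$\ln|F(i\tau,i\tau)|\le\tau^2W/2,\qquad|\operatorname{Im}g_j(i\tau,i\tau)|\le\tau W .$$

A holomorphic map $g$ from a disc of radius $\rho$ into the lower half-plane satisfies $|g'|\le2|\operatorname{Im}g|/\rho$ at the center. We apply this twice.

- Along the diagonal it gives $|g_j(i\tau,i\tau)-g_j(0,0)|\le2\tau W$.
- The function $\xi\mapsto g_j(i\tau-\xi,i\tau+\xi)$ is holomorphic for $|\operatorname{Im}\xi|<\tau$. By Gronwall's inequality it changes by at most $(e^2-1)\tau W\le7\tau W$ on $0\le\xi\le\tau$.

On this segment $g_2-g_1$ therefore differs from $-2m_U$ by at most $18\tau W$. Integrating, we obtain for $t=(-1+i)\tau$

$$\langle e^{\bar tS^+(U)}e^{tS^-(U)}\rangle=F(i\tau-\tau,i\tau+\tau)\le e^{-2\tau m_U+80\tau^2V(U)}. \tag{A1}$$

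For fixed $\sigma$, the polynomial $(e^{tS^-(U)}\psi)(\sigma)=(\partial^\sigma\Psi)(tf)$ has only negative roots. It equals $\psi(\sigma)\prod_i(1+ta_i)$, where $a_i\ge0$ and $\sum a_i=\phi(U)(\sigma)$. At $t=(-1+i)\tau$,

$$|1+ta_i|^2=1-2\tau a_i+2\tau^2a_i^2\ge e^{-2\tau a_i}.$$

Thus $\mathbb E\,e^{-2\tau\phi(U)}$ is bounded by the right side of (A1). Markov's inequality with $\tau=m_U/(160V(U))$ proves (c). ∎

## Appendix B: Paths of bad blocks

We adapt Sznitman's binary renormalization scheme [17]. Hypothesis (H) gives only averaged decay of correlations, so at each step we select a weakly correlated pair. Constants here may depend on $A$. We identify a set of blocks with the union of its sites.

**Joint probability.** Let $U$ consist of $k$ blocks at mutual distance at least 4. No term of $H$ touches two of the regions $X_Q$.

Let $T_Q$ be the off-diagonal part of the terms of $-H$ touching $X_Q$, so $\|T_Q\|\le Cb^2$. Consider $j$ specified regions in the stationary process. The expected product of their jump numbers in $[0,s]$ is a time-ordered integral of the $T_Q$, separated by contractions $e^{-t(H-E_0)}$. The probability that all $j$ regions contain a jump is thus at most $(Cb^2s)^j$.

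If all $k$ blocks are bad for $\sigma$, the expected number of failures exceeds $k/2$. Hence at least $k/4$ blocks fail with probability at least $1/3$. In that case some subfamily $U'$ of at least $k/8$ blocks has one of two properties: all its regions contain a jump, or $\phi(U')(\sigma_s)<m/2$.

Nonnegativity of the correlations gives $V(U')\le64V(U)$. By stationarity and Lemma 1(c), for large $b$,

$$\mathbb P(\text{all blocks of }U\text{ are bad})\le3\cdot2^k\Big[(Cb^2e^{-b})^{k/8}+e^{-c/V(U)}\Big]. \tag{B1}$$

**Families of test sets.** Put $\beta=\ln b^2$ and $\theta=4^{1/A}<2$. Define

$$M_j=\lceil e^{\beta\theta^j}\rceil,\qquad t_0=0,\qquad d_j=2t_j+4,\qquad t_{j+1}=M_jd_j .$$

Since $d_{j+1}\le3M_jd_j$, we have $\ln d_j\le C\beta\theta^j$.

Let $\mathcal C_0(Q)$ contain only the set $\{Q\}$. Let $\mathcal C_{j+1}(Q)$ consist of the unions $U\cup U'$ such that:

- $U\in\mathcal C_j(Q')$ and $U'\in\mathcal C_j(Q'')$, with $Q',Q''$ within distance $t_{j+1}$ of $Q$;
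- $U$ and $U'$ are at distance at least 4;
- $\langle S^y(U)S^y(U')\rangle\le2\cdot4^{-j}\beta^{-A}$.

These families are deterministic. The largest size $Z_j$ of a family at level $j$ obeys $Z_{j+1}\le d_{j+1}^4Z_j^2$. Because $\theta<2$, this gives $\ln Z_j\le C\beta2^j$.

The largest value $V_j$ of $V$ at level $j$ obeys $V_0\le\beta^{-A}$ and $V_{j+1}\le V_j/2+4^{-j}\beta^{-A}$. Hence $V_j\le5\cdot2^{-j}\beta^{-A}$.

**Every long path contains a test set.** We claim that a $*$-path from $Q$ to distance $t_j$ contains a member of $\mathcal C_j(Q)$ lying within distance $t_j$ of $Q$. This is trivial for $j=0$.

Given a path to distance $t_{j+1}$, take its first blocks at distances $id_j$, for $0\le i<M_j$. From each of them the path continues to distance $t_j$. By induction it contains sets $U_i$ of level $j$, which lie in annuli at mutual distance at least 4. Applying (H) to their union gives

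$$M_j^{-2}\sum_{i\ne i'}\langle S^y(U_i)S^y(U_{i'})\rangle\le V\Big(\bigcup_iU_i\Big)\le\nu(M_j)\le4^{-j}\beta^{-A}.$$

Some pair therefore has correlation at most $2\cdot4^{-j}\beta^{-A}$, which proves the claim.

Now let $t_j\le t<t_{j+1}$. A union bound and Eq. (B1) with $k=2^j$ give, for large $b$,

$$q(t)\le\exp\big(C\beta2^j-c\beta^A2^j\big).$$

Since $A>2$ and $\ln(1+t)\le C\beta2^j$, Lemma 4 follows. ∎

## Appendix C: Infrared bound near the uniform model

Let $H^0$ be the Hamiltonian with couplings $J^0$ and field $h$, and let $E^0$ be its ground-state energy. Write $Y_u=S^y_u$. Gaussian domination [6,7] states that, for every real function $y$ on the even torus,

$$H^0-E^0\ge\sum_{\langle uv\rangle}\Big[(Y_u-Y_v)(y_u-y_v)-\tfrac12(y_u-y_v)^2\Big]. \tag{C1}$$

The field does not affect the standard proof. In a basis where $S^x$ and $S^y$ are real, it is a real one-site term that is symmetric under every mirror.

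In the ground state of $H$ we have

$$\langle H^0\rangle-E^0\le2\|H-H^0\|\le C\epsilon N .$$

We convert this energy bound into a bound on fluctuations by a weak measurement. Related measurements are used in Ref. [9]. Put

$$\lambda_k=\sum_{i=1,2}2(1-\cos k_i),\qquad\mathcal S(k)=N^{-1}\sum_{u,v}e^{ik\cdot(u-v)}\langle Y_uY_v\rangle .$$

Let $\mathcal K=-\mathcal K$ be a set of nonzero momenta. Let $\mathcal A$ be the Fourier multiplier equal to $\sqrt{\lambda_k}$ on $\mathcal K$ and zero elsewhere. For real $y$ with Fourier support in $\mathcal K$, define

$$G_y\propto\exp\big[-\tfrac14(Y-y)\cdot\mathcal A(Y-y)\big],\qquad\int G_y^2\,dy=1 .$$

Each term of $H^0$ is a sum of at most nine bounded pieces. Each piece shifts the eigenvalues $(Y_u)$ by a fixed vector $\Delta$ with $|\Delta|_1\le2$. The map $O\mapsto\int G_yOG_y\,dy$ multiplies this piece by $e^{-\Delta\cdot\mathcal A\Delta/8}$, and

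$$\Delta\cdot\mathcal A\Delta\le4N^{-1}\sum_{\mathcal K}\sqrt{\lambda_k}.$$

The measurement therefore changes $\langle H^0\rangle$ by at most $C\sum_{\mathcal K}\sqrt{\lambda_k}$.

Apply Eq. (C1) to $G_y\psi$ and integrate over $y$. The outcome $y$ is the projection of $Y$ on $\mathcal K$ plus independent Gaussian noise, of variance $\lambda_k^{-1/2}$ per mode. Hence

$$\tfrac12\sum_{\mathcal K}\lambda_k\big[\mathcal S(k)-\lambda_k^{-1/2}\big]\le C\epsilon N+C\sum_{\mathcal K}\sqrt{\lambda_k}.$$

Choose $\mathcal K$ to be the set where $\mathcal S(k)>C'\lambda_k^{-1/2}$, with $C'$ a large constant. We obtain

$$\frac1N\sum_{k\ne0}\lambda_k\big[\mathcal S(k)-C'\lambda_k^{-1/2}\big]_+\le C\epsilon. \tag{C2}$$

For $|U|=n$, let $\hat f(k)=n^{-1}\sum_{u\in U}e^{ik\cdot u}$. By periodicity,

$$V(U)\le p^2\bar V(U),\qquad\bar V(U)=N^{-1}\sum_k|\hat f(k)|^2\mathcal S(k).$$

Also $|\hat f|\le1$ and $N^{-1}\sum_k|\hat f|^2=1/n$. There are three contributions to $\bar V(U)$.

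- The modes with $|k|_\infty\le1/\ell$ contribute at most $2\bar V(B_\ell)$, because $|\hat f|^2\ge1/2$ there for the set $B_\ell$.
- On the other modes, the part of $\mathcal S$ exceeding $C'\lambda_k^{-1/2}$ contributes at most $C\epsilon\ell^2$, by Eq. (C2).
- The rest is at most $C'N^{-1}\sum_{k\ne0}|\hat f|^2\lambda_k^{-1/2}\le Cn^{-1/2}$, as one sees by splitting the sum at $|k|=n^{-1/2}$.

For $J=J^0$ we have $V=\bar V$, and Eq. (C2) holds with $\epsilon=0$. Only the last contribution and the mode $k=0$ remain, and that mode gives $V(\Lambda)$. This proves Lemma 2(a). ∎
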